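# Smooth transonic accretion discs with a vacuum boundary for the relativistic Euler system on Kerr black holes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a slender gaseous torus of constant angular momentum which overflows its cusp and falls into a Kerr black hole. For every subextremal spin and every adiabatic exponent $\gamma>1$, we construct an exact stationary solution of the relativistic Euler system which describes the overflow. It starts in the subsonic part of the torus, becomes supersonic without shocks, and crosses the event horizon. Its upper and lower surfaces are physical vacuum boundaries. We prove local uniqueness for given entrance data and determine the accretion rate, the thickness and the sonic surface to leading order. This justifies the vertically averaged disc model near the cusp. The linearized equation is of mixed type and degenerates on the free boundary. A multiplier built from the thickness of the disc gives estimates which are uniform from the entrance to the horizon, and a Nash–Moser iteration completes the construction.

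## 1. Introduction and main results

We study stationary flows of a gas which rotates around a black hole, falls into it, and is bounded by vacuum. The gas obeys the relativistic Euler system

$$\nabla\cdot(\rho u)=0,\qquad \nabla\cdot(\rho\mathfrak h\,u\otimes u+p\,g^{-1})=0,\qquad g(u,u)=-1. \tag{1.1}$$

Here $g$ is the Kerr metric of mass $1$ and spin $a\in(-1,1)$, $u$ is the four-velocity and $\rho$ is the rest mass density. The pressure, the enthalpy and the sound speed are given by

$$p=\rho^\gamma,\qquad \mathfrak h=1+(n+1)\rho^{1/n},\qquad c_s^2=\frac{\mathfrak h-1}{n\mathfrak h},\qquad n=\frac1{\gamma-1}>0 .$$

Equilibrium tori of constant angular momentum were found in [2, 11, 13]. The largest torus of a given angular momentum has a cusp on its inner side. If the gas overflows the cusp, it flows into the hole. Kozłowski, Jaroszyński and Abramowicz [13] estimated the resulting accretion rate. The transonic flow is usually described by one-dimensional models [3, 8], in which the vertical structure is prescribed or averaged out.

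Papaloizou and Szuszkiewicz [16] formulated the two-dimensional problem for irrotational flow in a pseudo-Newtonian potential and solved it numerically in the subsonic region. They observed that there must also be a supersonic layer next to the vacuum, which they did not compute. The validity of vertical averaging was examined in [1]. It was questioned by Beskin and Tchekhovskoy [7], who used numerical solutions and local expansions at the sonic point. To our knowledge, no existence theorem for the two-dimensional free boundary problem was known, even in a Newtonian model.

The rigorous theory treats the two main difficulties separately. Smooth transonic flows between fixed boundaries, with density bounded away from zero, were constructed in [5, 14, 18, 20, 21]. The time-dependent problem with a physical vacuum boundary was solved locally in [9, 12], and for the relativistic system in [10]. Makino [15] treated spherically symmetric stars by the Nash–Moser method. In a stationary disc both difficulties occur on the same cross-section: an elliptic core lies between two hyperbolic layers, and the equation degenerates at their outer edges.

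We use ingoing Kerr coordinates $(T,r,z,\varphi)$, where $z$ is the cosine of the polar angle. Put $\Sigma=r^2+a^2z^2$ and $\Delta=r^2-2r+a^2$, and let $r_-<r_+$ be the roots of $\Delta$. The volume density is $\Sigma$, and

$$\Sigma g^{-1}=\Delta\partial_r^2+2\big((r^2+a^2)\partial_T+a\partial_\varphi\big)\partial_r+(1-z^2)\partial_z^2+\frac{(\partial_\varphi+a(1-z^2)\partial_T)^2}{1-z^2}.$$

We look for irrotational flows with constant energy $E$ and angular momentum $L$:

$$\mathfrak h\,u^\flat=d\big(-ET+L\varphi+\psi(r,z)\big).$$

Set

$$l=L-aE,\quad P=Er^2-al,\quad \nu^2=L^2+a^2(1-E^2),\quad R=P^2-\Delta(r^2+l^2).$$

The normalization of $u$ determines $H:=\Sigma(\mathfrak h^2-1)/2$ by

$$2H=-\Delta\psi_r^2+2P\psi_r-r^2-l^2-(1-z^2)\psi_z^2-\nu^2z^2-\frac{L^2z^4}{1-z^2}. \tag{1.2}$$

Since $dp=\rho\,d\mathfrak h$, the system (1.1) reduces to

$$\partial_r\Big(\frac\rho{\mathfrak h}(\Delta\psi_r-P)\Big)+\partial_z\Big(\frac\rho{\mathfrak h}(1-z^2)\psi_z\Big)=0. \tag{1.3}$$

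The principal symbol of (1.3) is the $(r,z)$ block of $g^{-1}-(c_s^{-2}-1)u\otimes u$. For $r>r_+$ the equation is elliptic where $\mathcal M<1$ and hyperbolic where $\mathcal M>1$. Here $\mathcal M$ is the meridional Mach number,

$$\mathcal M^2=(c_s^{-2}-1)\,\Sigma\Big(\frac{(u^r)^2}{\Delta}+\frac{(u^z)^2}{1-z^2}\Big).$$

### 1.1. Background thin discs

A torus with a cusp is slender when its parameters are close to those of the marginally stable circular orbit [6]. These are given by

$$3a=\sqrt{r_0}\big(4-\sqrt{3r_0-2}\big),\quad r_0\in(1,9),\qquad E_0^2=1-\frac2{3r_0},\qquad L_0=aE_0+\frac{r_0}{\sqrt3},$$

with $E_0>0$. One has $r_0>r_+$. For these values $\nu^2=2r_0$ and $R=(1-E_0^2)\,r(r_0-r)^3$.

Fix $\delta>0$, $\xi_{en}\in(-1,1)$ and $r_{ex}\in(r_-,r_+)$. Let $\mu>0$ be small and put $m=2n+1$. Constants, including those in $O(\cdot)$, $\lesssim$ and $\asymp$, may depend on $a,\gamma,\delta,\xi_{en},r_{ex}$ and on the number of derivatives, but not on $\mu$. We choose $(E,L)$ so that

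$$R=(1-E^2)\,r\,\big(x^3-3\mu^2x+(2+\delta)\mu^3\big),\qquad x=r_*-r,\quad r_*=\frac2{3(1-E^2)}. \tag{1.4}$$

To leading order the centre of the torus is at $x=-\mu$ and the cusp is at $x=\mu$. The number $\delta$ measures the overflow. The entrance $r_{en}=r_*-\xi_{en}\mu$ lies between the centre and the cusp, and the exit $r_{ex}$ lies inside the black hole.

The vertically averaged model for the radial speed $U$ and the half-thickness $Z$ is

$$U^2+\nu^2\Delta Z^2=R,\qquad Z^mU=Jr^{2n},\qquad J=\text{const}. \tag{1.5}$$

Given a positive solution, define

$$dt=-\nu\,\frac{dr}U,\qquad \tau=(x+2\mu)^{-1/2},\qquad \sigma=\frac{\nu^2\Delta Z^2}{U^2},\qquad \zeta=\frac{Z'}Z .$$

A prime on a function of $t$ denotes $d/dt$. Note that $c\le\tau\le\mu^{-1/2}$. For real $k$, let $S^k$ be the class of $\mu$-dependent smooth functions of $t$, or of $t$ and $y\in[-1,1]$, with

$$|\partial_t^i\partial_y^jf|\le C_{ij}\,\tau^{k-i}\quad\text{for all }i,j .$$

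In particular $\mu\in S^{-2}$.

**Proposition 1.1.** *For small $\mu$, (1.4) has a unique solution $(E,L)$ near $(E_0,L_0)$. The system (1.5) has a smooth positive solution on $[r_{ex},r_{en}]$ such that $\sigma=m$ at exactly one point $r_c=r_0-\mu+O(\mu^2)$, and*

$$J=r_0^{-2n}\Big(\frac m{2r_0\Delta(r_0)}\Big)^{m/2}\Big(\frac{\delta\mu^3}{3(n+1)}\Big)^{n+1}(1+O(\mu)). \tag{1.6}$$

*Moreover,*

$$\tau'\asymp-1,\quad Z^2\asymp\mu^{3+3/m}\tau^{6/m},\quad \zeta\in S^{-1},\quad r'\in S^{-3},\quad Z^2\in\mu^3S^0,\quad \sigma\in(\mu\tau^2)^3S^0, \tag{1.7}$$

$$\sigma'-(4n+4)\zeta\sigma\in S^{-3},\qquad \zeta\le-c\tau^{-1}+C\tau^{-3},\qquad \sigma'\le C\tau^{-2}, \tag{1.8}$$

$$\tau\asymp\mu^{-1/2}\ \text{ and }\ \sigma'\le-c\,\sigma\tau^{-1}\qquad\text{wherever }\sigma\ge n. \tag{1.9}$$

*Proof.* We have

$$R/r=-(1-E^2)r^3+2r^2-\nu^2r+2l^2=(1-E^2)(x^3+A_1x+A_0),$$

and $A_0=A_1=0$ at $(E_0,L_0)$. The map $(E,l)\mapsto(A_0,A_1)$ is locally invertible there if $\partial_E(R/r)=2rP$ and $\partial_l(R/r)=-2(Lr-2l)$ have nonzero Wronskian at $r_0$. This holds because

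$$LrP-(Lr-2l)\,\partial_r(rP)=-\tfrac89\,r_0^{5/2}\big(\sqrt{3r_0-2}-1\big)^2\quad\text{at }r=r_0 .$$

Hence (1.4) is solvable, with $(E,L)=(E_0,L_0)+O(\mu^2)$. With $d=x+2\mu$ we have $R\asymp(x-\mu)^2d+\delta\mu^3\asymp d^3$.

Where $\Delta>0$, (1.5) is equivalent to $U^2=R/(1+\sigma)$ and

$$\mathcal G(\sigma)\mathcal A=J^2,\qquad \mathcal G(\sigma)=\frac{\sigma^m}{(1+\sigma)^{m+1}},\qquad \mathcal A=\frac{R^{m+1}}{(\nu^2\Delta)^mr^{4n}} .$$

The only critical point of $\mathcal G$ is a nondegenerate maximum at $\sigma=m$. For $\xi=x/\mu$ and $x\le x_1$, with $x_1>0$ small and fixed,

$$\partial_\xi\log\mathcal A=\frac{3(m+1)(\xi^2-1)}{\xi^3-3\xi+2+\delta}+O(\mu).$$

So in this range $\mathcal A$ has a single critical point, a nondegenerate minimum at $\xi=1+O(\mu)$. Call the corresponding radius $r_c$ and put $J^2=\mathcal G(m)\mathcal A(r_c)$. This gives (1.6).

Both sides of $\log(\mathcal G(m)/\mathcal G(\sigma))=\log(\mathcal A/\mathcal A(r_c))$ have smooth monotone square roots. We thus obtain a smooth decreasing solution $\sigma(x)$, with uniform bounds for bounded $\xi$. For large $\xi$, $\log\sigma$ is a function of $\log(\mathcal A/\mathcal A(r_c))$ with bounded derivatives and with slope at most $-c$. Hence, for $x\le x_1$,

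$$\sigma\asymp(\mu/d)^{3+3/m},\qquad -\partial_x\log\sigma\asymp d^{-1},\qquad |(d\partial_x)^j\log\sigma|\le C_j\quad(j\ge1).$$

For $x\ge x_1/2$ we continue this branch by solving $U^2+\nu^2\Delta(Jr^{2n}/U)^{2/m}=R$ near $U=\sqrt R$ with the implicit function theorem.

Now $U\asymp d^{3/2}$ and $\partial_t=\nu^{-1}U\partial_x$, so $\tau\partial_t$ and $d\partial_x$ generate the same classes. This gives (1.7) and (1.9). Differentiating $\sigma=\nu^2J^{-2}\Delta r^{-4n}Z^{4n+4}$ gives the first relation in (1.8). The other two follow from it for $x\le x_1$, and they are trivial where $\tau$ is bounded. $\square$

### 1.2. Smooth transonic discs with a vacuum boundary

**Problem 1.2.** *Let $(E,L)$ be given by (1.4). Find a smooth function $z_*(r)>0$, and a smooth function $\psi$, even in $z$, on*

$$\Omega=\{r_{ex}\le r\le r_{en},\ |z|\le z_*(r)\},$$

*with the following properties.*

1. *$H>0$ for $|z|<z_*$, while $H=0$ and $H_z\neq0$ for $|z|=z_*$.*
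2. *Equation (1.3) holds for $|z|<z_*$, and $u$ is tangent to the surfaces $z=\pm z_*$.*
3. *$u$ is future directed, $u^r<0$, and the flow is subsonic at the point $(r_{en},0)$.*

Property 1 is the physical vacuum condition. We write

$$y=z/z_*(r),\qquad w=1-y^2,\qquad I_n=\int_{-1}^1w^n\,dy .$$

The first main result gives existence and describes the flow.

**Theorem 1.3.** *For all sufficiently small $\mu$, Problem 1.2 has a solution with the following properties.*

*(i) There is a solution $b_0\asymp1$, with $b_0-1\in S^{-2}$, of*

$$(\partial_t+\zeta)^2b_0+b_0=b_0^{-\gamma}, \tag{1.10}$$

*such that, throughout $\Omega$,*

$$z_*=Zb_0\big(1+O(\mu^{1/2}\tau^{-1})\big),\qquad 2H=\nu^2Z^2b_0^{-1/n}w\,\big(1+O(\mu^{1/2}\tau^{-1})\big),$$

$$\Sigma\mathfrak h\,u^r=-U(1+O(\mu)).$$

*(ii) With $J$ as in (1.6), the accretion rate is*

$$\dot M:=-2\pi\int_{-z_*}^{z_*}\Sigma\rho u^r\,dz=2\pi I_n\Big(\frac{r_0}{n+1}\Big)^nJ\,(1+O(\mu)).$$

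*(iii) For $r>r_+$ one has $\mathcal M^{-2}=\sigma w/(2n)+O(\mu)$. The sonic set is a single smooth arc. Its two ends lie on the entrance, it does not meet the vacuum boundary, and it crosses the equator where $\sigma=2n+O(\mu)$. At the critical point $(r_c,0)$ of the averaged model,*

$$\mathcal M^2=\frac2{\gamma+1}+O(\mu).$$

The second main result shows that entrance data determine this flow locally. Neither the accretion rate nor any condition at the exit is prescribed.

**Theorem 1.4.** *There is an integer $k_0$ with the following property. Let $(z_*,\psi)$ be the solution in Theorem 1.3, and let $(\tilde z_*,\tilde\psi)$ be another solution of Problem 1.2. Assume that $\tilde z_*(r_{en})=z_*(r_{en})$, that $\tilde\psi_z=\psi_z$ on the entrance, and that $\tilde\psi_r=\psi_r$ on the part of the entrance where $(c_s^{-2}-1)\Sigma(u^r)^2\ge\Delta$ for the first solution. If*

$$\tilde z_*-z_*\qquad\text{and}\qquad\tilde\psi(r,\tilde z_*y)-\psi(r,z_*y)$$

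*are sufficiently small in $C^{k_0}$, depending on $\mu$, then $\tilde z_*=z_*$ and $\tilde\psi-\psi$ is constant.*

**Remark 1.5.** *Near the cusp $b_0=1+O(\mu)$, so the averaged model (1.5) is accurate through the whole sonic region. Its critical point is subsonic on the equator, with the Mach number known from such models [8]. At distances of order one from the cusp, the thickness obeys the dynamical equation (1.10); compare the formal equations in [1, 7]. The power $n+1$ of the overflow in (1.6) is the one predicted in [13].*

**Remark 1.6.** *The results concern slender irrotational discs fed through an entrance, and the entrance data are those produced by the construction. We do not treat thick tori, arbitrary entrance data or stability in time.*

**Remark 1.7.** *Weighted derivatives along the flow are classical multipliers for transonic problems. We follow [5, 14, 20] in using them together with a third order regularization; see also [19] for radial multipliers for rotating supersonic flows. The new point is that the weight $Z^{4n}$ cancels the coefficient which changes sign. The resulting estimate holds up to the vacuum boundary and is uniform on an interval of length $\mu^{-1/2}$. We also use Alinhac's good unknown [4] and a Nash–Moser scheme with an approximate inverse, as in Zehnder [22].*

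Section 2 fixes the domain and constructs approximate solutions. Section 3 solves the linearized problem. Theorems 1.3 and 1.4 are proved in Section 4.

## 2. Approximate solutions

Let $I=[t_{en},t_{ex}]$ be the range of $t$. Since $\xi_{en}$ and $r_{ex}$ are arbitrary, Proposition 1.1 holds on an interval $I'$ which contains a neighbourhood of $I$ of fixed size. In this section we work on $I'$.

### 2.1. Reformulation on a fixed domain

Define $\psi_0(r)$ by $\partial_r\psi_0=(P-U)/\Delta$. We have $P(r_0)>0$, and $P^2\ge R>0$ for $r\ge r_+$. Hence $P(r_+)=U(r_+)$, and $\psi_0$ is smooth across the horizon.

The unknown is a triple $X=(q(t),b(t),f(t,y))$, with $b>0$ and $f$ even in $y$. We set

$$z_*=Zb,\qquad z=Zby,\qquad \psi=\psi_0+\nu\Big(\int Z^2q\,dt+Z^2f\Big).$$

Put

$$e=b'+\zeta b,\qquad B=f_y/b,\qquad A=q+f_t+2\zeta f-eyB .$$

Then $P-\Delta\psi_r=U(1+\sigma A)$ and $\psi_z=\nu ZB$. By (1.2) and (1.5), $2H=\nu^2Z^2h$, where

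$$h=1-2A-\sigma A^2-(1-z^2)B^2-b^2y^2\Big(1+\frac{L^2z^2}{\nu^2(1-z^2)}\Big).$$

The equation of state gives

$$\frac\rho{\mathfrak h}=\Big(\frac{\nu^2Z^2h}{2(n+1)r^2}\Big)^n\chi,\qquad \chi=\frac1{\mathfrak h}\Big(\frac{2r^2}{\Sigma(\mathfrak h+1)}\Big)^n=1+O(Z^2).$$

Here $\chi$ is a smooth function of $(r,z,Z^2h)$. Using $Z^mU=Jr^{2n}$, we find that (1.3) becomes $\operatorname{div}(h^nW)=0$ in the variables $(t,y)$, where $W=(\alpha,\beta)$ and

$$\alpha=\chi b(1+\sigma A),\qquad \beta=\chi\big[(1-z^2)B-ey(1+\sigma A)\big].$$

We shall therefore solve $\mathcal F(X)=0$, where

$$\mathcal F_1(X)=h\operatorname{div}W+nW\cdot\nabla h,\qquad \mathcal F_2(X)=h|_{y=1}. \tag{2.1}$$

The map $\mathcal F$ is a smooth function of the derivatives of $X$ of order at most two. Its coefficients are bounded in every $C^k$, uniformly in $\mu$.

### 2.2. Construction of approximate solutions

**Lemma 2.1.** *Equation (1.10) has a solution $b_0\asymp1$ with $b_0-1\in S^{-2}$.*

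*Proof.* Let $\mathcal O(b)=(\partial_t+\zeta)^2b+b-b^{-\gamma}$. Then $\mathcal O(1)\in S^{-2}$. If $\log b\in S^{-2}$ and $\mathcal O(b)\in S^{-2j}$ with $j\ge1$, then replacing $b$ by $b\exp(-\mathcal O(b)/(1+\gamma))$ gives a residual in $S^{-2j-2}$. Borel summation, with cut-offs in $\tau$ independent of $\mu$, gives $b_\infty$ with $\log b_\infty\in S^{-2}$ and $\mathcal O(b_\infty)\in S^{-k}$ for all $k$.

Let $b_0$ solve (1.10) with the Cauchy data of $b_\infty$ at the left end of $I'$. Put $\tilde b=b_0-b_\infty$ and $V(b)=b^2/2+nb^{-1/n}$. Since $V_{bb}\ge1$,

$$\mathsf E:=(\tilde b')^2+2\big(V(b_0)-V(b_\infty)-V_b(b_\infty)\tilde b\big)\ge(\tilde b')^2+\tilde b^2 .$$

As long as $\tilde b$ is small, $\mathsf E'\le C\tau^{-1}\mathsf E+C_k\tau^{-k}\mathsf E^{1/2}$. As $\tau'\asymp-1$, Gronwall's inequality gives $\mathsf E^{1/2}\le C_k\tau^{1-k}$ for all large $k$. This closes the argument for $\tau\ge\tau_0$, with $\tau_0$ large and fixed.

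The remaining interval has bounded length. On it $(b_0')^2+2V(b_0)$ grows at most exponentially, so $b_0$ stays in a compact subset of $(0,\infty)$. Bounds for the higher derivatives follow from the equation. $\square$

Let $e_0=b_0'+\zeta b_0$ and

$$X_0=\Big(\tfrac12(1-b_0^{-1/n}),\ b_0,\ \tfrac12b_0e_0y^2\Big).$$

For this triple $A\in S^{-2}$ and $B=e_0y\in S^{-1}$. If we drop the terms containing $\sigma$, $z^2$ or $\chi-1$, then (1.10) gives exactly $h=b_0^{-1/n}w$, $\alpha=b_0$ and $\beta=0$. These expressions solve (2.1). Restoring the dropped terms and using (1.7), we get

$$h-b_0^{-1/n}w\in\mu S^{-2},\qquad \alpha-b_0\in\mu S^0,\qquad \beta\in\mu S^{-1},\qquad \mathcal F(X_0)\in\mu S^{-1}\times\mu S^{-2}. \tag{2.2}$$

Put $\omega=\mu^{3/4}\in S^{-3/2}$.

**Lemma 2.2.** *For each $k\in\{\frac12,\frac32,\dots\}$ there is a triple $X$ with*

$$X-X_0\in\omega S^{-1/2}\times\omega S^{-1/2}\times\omega S^{-3/2},\qquad \mathcal F(X)\in\omega S^{-k-1}\times\omega S^{-k}.$$

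*Every such triple satisfies*

$$h-w,\ \alpha-1,\ b-1,\ A\in S^{-2},\qquad B\in S^{-1},\qquad \beta,\ e-\zeta\in S^{-3}. \tag{2.3}$$

*Proof.* The relations (2.3) follow from (2.2) and the bound on $X-X_0$. For $k=\frac12$ take $X_0$.

Given $X$ for some $k$, we add $\hat q,\hat b\in\omega S^{-k}$ and $\hat f\in\omega S^{-k-1}$. We denote increments by hats, and equality modulo $\omega S^{-k-2}$ by $\equiv$. By (2.3),

$$\hat A\equiv\hat q,\qquad \hat h\equiv-2\hat q-2y^2\hat b,\qquad \hat\alpha\equiv\hat b+\sigma\hat q,\qquad \hat\beta\equiv\hat f_y+\beta^*,$$

where $\beta^*=-B\hat b-y(\hat b'+\zeta\hat b)-ey\sigma\hat q\in\omega S^{-k-1}$. Consequently

$$\hat{\mathcal F}_1\equiv\partial_t\mathsf m+w^{1-n}\partial_y\big(w^n(\hat f_y+\beta^*)\big),\qquad \hat{\mathcal F}_2\equiv-2(\hat q+\hat b),$$

with $\mathsf m=w(\hat b+\sigma\hat q)-2n(\hat q+y^2\hat b)$.

Since $2n\int y^2w^{n-1}dy=I_n$ and $2n\int w^{n-1}dy=mI_n$, we have

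$$\int_{-1}^1w^{n-1}\mathsf m\,dy=I_n(\sigma-m)\hat q .$$

With $t_c=t(r_c)$, we choose

$$\hat q=-\frac1{I_n(\sigma-m)}\int_{t_c}^t\int_{-1}^1w^{n-1}\mathcal F_1\,dy\,dt,\qquad \hat b=\tfrac12\mathcal F_2-\hat q .$$

The integral belongs to $\omega S^{-k}$, because $k>0$ and $\tau(t_c)\asymp\max\tau$. By (1.9), $\sigma-m$ has a uniformly simple zero in the variable $\mu^{1/2}(t-t_c)$, and it is bounded away from zero elsewhere. Hence $\hat q,\hat b\in\omega S^{-k}$.

The even function $\mathcal F_1+\partial_t\mathsf m$ now has mean zero with respect to $w^{n-1}dy$. Therefore

$$\hat f_y=-\beta^*-w^{-n}\int_{-1}^yw^{n-1}(\mathcal F_1+\partial_t\mathsf m)\,dy,\qquad \hat f(t,0)=0,$$

defines an even function $\hat f\in\omega S^{-k-1}$, smooth up to $y=\pm1$. Both components of the new residual lie in $\omega S^{-k-2}$. This completes the induction. $\square$

From now on

$$N=\frac52+\frac3m,$$

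and $X_{app}$ is the triple of Lemma 2.2 for a fixed $k\ge N+2$.

## 3. The linearized problem

Let $\|f\|_k$ be the $C^k$ norm of $f(t,\cos\vartheta)$ on $I\times(\mathbb R/2\pi\mathbb Z)$. A function is smooth in $(t,y)$ if and only if all these norms are finite, and $\|f_y\|_k\le C_k\|f\|_{k+2}$. For triples $Y$ and pairs $G=(G_1,G_2)$ with the parity of $X$ and $\mathcal F$, set

$$|Y|_k=\|\tau^NY\|_k,\qquad [G]_k=\|\tau^{N+2}G\|_k .$$

Thus $[\mathcal F(X_{app})]_k\le C_k\mu^{3/4}$. We use the standard interpolation, product and composition inequalities for $C^k$ norms, whose constants do not depend on the length of $I$.

The letter $s$ denotes an integer which depends only on $n$ and is enlarged finitely many times. Throughout this section

$$X=X_{app}+Y,\qquad |Y|_s\le\mu^{1/4}. \tag{3.1}$$

We extend $Y$, and the data $G$ below, to $I'$ by applying Seeley's extension operator [17] to $\tau^NY$ and $\tau^{N+2}G$. This operator is bounded on every $C^k$.

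### 3.1. Reduction to a normal form

Given $\dot b(t)$ and a function $v(t,y)$ even in $y$, consider the variation $\dot X=(\dot q,\dot b,\dot f)$ with

$$\dot q=Z^{-2}v_t(t,0),\qquad \dot f=Z^{-2}\big(v-v(t,0)\big)+\frac{\dot b}b\,yf_y. \tag{3.2}$$

Up to a constant, $\nu v$ is the variation of $\psi$ at fixed $(r,z)$. As functions of $(r,z)$, the quantities $h$ and $\mathcal F_1/b$ depend on $\psi$ but not on $b$. Hence

$$\mathcal F_1'(X)\dot X=Z^{-2}\mathcal Lv+\frac{\dot b}b\,\partial_y(y\mathcal F_1),\qquad \mathcal F_2'(X)\dot X=\Big(-Z^{-2}\kappa\,W\cdot\nabla v+\frac{\dot b}b\,h_y\Big)\Big|_{y=1}, \tag{3.3}$$

where $\kappa=2/(\chi b)$ and $Z^{-2}\mathcal Lv$ is the variation of $\mathcal F_1$ for $\dot b=0$.

For $\dot b=0$, the variations of $h$ and $W$ are $-Z^{-2}\kappa W\cdot\nabla v$ and $Z^{-2}M\nabla v$, with

$$M=\chi\begin{pmatrix}b\sigma&-\sigma ey\\-\sigma ey&(1-z^2+\sigma e^2y^2)/b\end{pmatrix}-\kappa\frac{\chi_h}\chi\,W\otimes W,\qquad \chi_h=O(Z^2).$$

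It follows that $\mathcal L=a_{11}\partial_t^2+a_{12}\partial_t\partial_y+a_{22}\partial_y^2+c_1\partial_t+c_2\partial_y$, where

$$a_{11}=hM_{11}-n\kappa\alpha^2,\qquad a_{12}=2(hM_{12}-n\kappa\alpha\beta),\qquad a_{22}=hM_{22}-n\kappa\beta^2,$$

$$\begin{aligned}c_j={}&h(\partial_tM_{1j}+\partial_yM_{2j}-2\zeta M_{1j})+n(h_tM_{1j}+h_yM_{2j})\\&-\kappa W_j\operatorname{div}W-nW\cdot\nabla(\kappa W_j)+2n\zeta\kappa\alpha W_j .\end{aligned}$$

At $y=1$ consider the three quantities

$$d_1=a_{12},\qquad d_2=a_{22},\qquad d_3=c_2-n\partial_ya_{22}.$$

By the formulas above, they are linear combinations of $h,h_t,\beta,\beta_t$ at $y=1$. Also $h_y(t,1)\le-c$, and

$$nh_y\beta=\mathcal F_1-h\operatorname{div}W-n\alpha h_t .$$

Therefore

$$|d_1|+|d_2|+|d_3|\le C\tau^{-N-2}[\mathcal F(X)]_s\quad\text{on }I. \tag{3.4}$$

Define $\mathcal L^\sharp=\mathcal L-yd_1\partial_t\partial_y-d_2\partial_y^2-yd_3\partial_y$ and $\mathfrak a=(a_{22}-d_2)/w$. By (2.2), $\mathfrak a=b_0^{-\gamma}+O(\mu^{1/4})\ge c$. The choice of the $d_i$ allows us to write $\mathcal L^\sharp=\mathfrak a\mathcal N$ with

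$$\mathcal Nv=\Lambda v+Kv_{tt}+\tfrac12K_tv_t+\mathcal Cv_t-Dv_t+w\Theta v_y, \tag{3.5}$$

$$\Lambda=w^{1-n}\partial_y(w^n\partial_y),\qquad \mathcal C=w\Gamma\partial_y+\tfrac12w^{1-n}(w^n\Gamma)_y .$$

The coefficients are smooth, $K$ and $D$ are even in $y$, and $\Gamma$ and $\Theta$ are odd. The operator $\mathcal C$ is skew-symmetric in $L^2(w^{n-1}dy)$.

**Lemma 3.1.** *For $Y=0$, the following hold modulo $S^{-2}$:*

$$K\equiv\sigma w-2n,\qquad \Gamma\equiv-2\sigma\zeta y,\qquad D\equiv-2n\zeta(\sigma w+2),\qquad \Theta\equiv0 .$$

*For $Y$ as in (3.1), each of $\mathfrak a,K,\Gamma,D,\Theta$ changes by a term $\phi$ with $\|\tau^N\phi\|_k\le C_k|Y|_{k+s}$. Moreover, $K\le-c$ wherever $\sigma\le n$.*

*Proof.* For $Y=0$, (2.3) gives $\kappa\equiv2$, $M_{11}\equiv\sigma$, $M_{12}\equiv-\sigma\zeta y$, $M_{22}\equiv1$ and $d_i\equiv0$. Hence $\mathfrak a\equiv1$, $a_{11}\equiv\sigma w-2n$, $a_{12}\equiv-2\sigma\zeta yw$ and $c_2\equiv-2ny$. Also

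$$c_1\equiv\sigma'w+\tfrac12w^{1-n}(w^n\Gamma)_y-2\zeta(\sigma w-2n).$$

Thus $D\equiv-\frac12\sigma'w+2\zeta(\sigma w-2n)$, and (1.8) gives the stated form of $D$.

The second assertion is the composition inequality. Finally, (2.2) gives $K=\sigma w-2nb_0^{1+\gamma}+O(\mu^{1/4})$. For large $\tau$ the function $b_0$ is close to $1$, and for bounded $\tau$ we have $\sigma=O(\mu)$. In both cases $K\le-c$ if $\sigma\le n$. $\square$

### 3.2. Energy estimates for the linearized problem

Let $Q(t)>0$ and $\lambda=-Q'/Q$. Integration by parts over $[t_1,t_2]\times[-1,1]$ gives

$$\begin{aligned}-2\iint Qv_t\,\mathcal Nv\,w^{n-1}={}&\Big[Q\int(wv_y^2-Kv_t^2)w^{n-1}dy\Big]_{t_1}^{t_2}\\&+\iint Q\big((2D-\lambda K)v_t^2+\lambda wv_y^2-2w\Theta v_tv_y\big)w^{n-1}.\end{aligned} \tag{3.6}$$

**Lemma 3.2.** *There are constants $C_0,C_1$ such that, for small $\mu$, the functions*

$$\lambda_0=-4n\zeta+C_0\tau^{-2},\qquad \lambda_1=C_1\tau^{-2}$$

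*satisfy $\lambda_0\ge c\tau^{-1}$ and, for all real $\xi_1,\xi_2$,*

$$(2D-\lambda_0K)\xi_1^2+\lambda_0w\xi_2^2-2w\Theta\xi_1\xi_2\ge c\tau^{-1}(\xi_1^2+w\xi_2^2), \tag{3.7}$$

$$(-2K_t-\lambda_1K)\xi_1^2+\lambda_1w\xi_2^2-2w\Gamma_t\xi_1\xi_2\ge0. \tag{3.8}$$

*Proof.* In this proof $C$ and the implied constants do not depend on $C_0,C_1$. By Lemma 3.1 and $N>2$, the functions $\Theta$, $\Gamma_t$ and $K_t-\sigma'w$ are $O(\tau^{-2})$. The terms $\zeta\sigma w$ cancel in $2D-\lambda_0K$, leaving

$$2D-\lambda_0K=-8n(n+1)\zeta-C_0\tau^{-2}K+O(\tau^{-2}).$$

By (1.8), $\lambda_0\ge c\tau^{-1}+(C_0-C)\tau^{-2}$.

Where $\sigma\le n$ we have $K\le-c$ and $\sigma'\le C\tau^{-2}$. Therefore

$$2D-\lambda_0K\ge c\tau^{-1}+(cC_0-C)\tau^{-2},\qquad -2K_t-\lambda_1K\ge(cC_1-C)\tau^{-2}.$$

For large $C_0,C_1$ the mixed terms are absorbed, and both inequalities follow.

Where $\sigma\ge n$ we have $\tau\asymp\mu^{-1/2}$. Then the terms of order $\tau^{-2}$ in (3.7) are negligible for small $\mu$. Further,

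$$-2K_t-\lambda_1K=(-2\sigma'-\lambda_1\sigma)w+2n\lambda_1+O(\tau^{-2})+\lambda_1O(\tau^{-2}).$$

By (1.9), the first term is nonnegative for small $\mu$. So (3.8) holds if $C_1$ is large. $\square$

Define $Q_k$ by $-Q_k'/Q_k=\lambda_0+k\lambda_1$. Since $\int\tau^{-2}dt\le C$, each $Q_k$ is comparable to a constant multiple of $Z^{4n}$. By (1.7), $Z^{4n+4}$ is comparable to a constant multiple of $\tau^{2N+1}$. We can therefore normalize so that, uniformly in $\mu$,

$$Q_k\asymp\tau^{2N+1}Z^{-4}. \tag{3.9}$$

### 3.3. Solvability of the linearized problem

For a smooth pair $G$, put $\mathcal T_k=[G]_{k+s}+|Y|_{k+s}[G]_s$. Interpolation gives

$$(1+|Y|_{i+s})\,\mathcal T_j\le C_{ij}\mathcal T_{i+j}. \tag{3.10}$$

**Lemma 3.3.** *The equation $\mathcal L^\sharp v=Z^2G_1$ has a smooth solution on $I\times[-1,1]$, even in $y$, with*

$$\|\tau^NZ^{-2}\nabla v\|_k\le C_k\mathcal T_k\quad\text{for all }k .$$

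*Proof.* The proof has three steps.

**Step 1. Extension to the line.** Choose a smooth nondecreasing map $\varpi:\mathbb R\to I'$ which is the identity on $I$ and is locally constant outside a fixed neighbourhood of $I$. Its derivatives can be bounded independently of $\mu$. Replace $K,\Gamma,D,\Theta,\lambda_0,\tau,Z$ by their compositions with $\varpi$, and replace $\lambda_1$ by $\varpi'\cdot(\lambda_1\circ\varpi)$. Define $\mathcal N$ on $\mathbb R\times[-1,1]$ by (3.5), and extend $Q_k$ by its differential equation.

Then (3.7) is unchanged, and the left side of (3.8) is multiplied by $\varpi'\ge0$. So both inequalities hold on $\mathbb R$, and $Q_k\asymp Q_0$ there. Let $F$ be the extension of $Z^2G_1/\mathfrak a$, cut off outside a fixed neighbourhood of $I$. By (3.9),

$$\iint Q_0\tau|\partial_t^kF|^2w^{n-1}\le C_k\mathcal T_k^2\int_{I'}\tau^{-2}dt\le C_k\mathcal T_k^2 .$$

**Step 2. Existence and estimates of $t$-derivatives.** Let $\mathcal V$ be the space of even polynomials in $y$ of degree at most some fixed number. Let $\Pi$ be the orthogonal projection onto $\mathcal V$ in $L^2(w^{n-1}dy)$. Let $\mathcal H^j$ be the Sobolev space of order $j$ of $\mathcal V$-valued functions on $\mathbb R$, with weight $Q_0$. Since $\lambda_0\ge c\mu^{1/2}$, the map $\partial_t:\mathcal H^2\to\mathcal H^1$ is an isomorphism, with inverse $\int_{-\infty}^t$.

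For $\eta>0$ consider the bounded bilinear form on $\mathcal H^2$

$$-\iint Q_0\,\mathcal Nv\,\phi_t\,w^{n-1}+\eta\iint v_{tt}(Q_0\phi_t)_t\,w^{n-1}.$$

For $\phi=v$, the second term equals $\eta\iint(Q_0v_{tt}^2-\frac12Q_0''v_t^2)w^{n-1}$. By (3.6) and (3.7), the form is coercive if $\eta$ is small, depending on $\mu$. The Lax–Milgram theorem gives a solution of

$$\Pi(\mathcal Nv+\eta v_{ttt}-F)=0 .$$

This is a system of ordinary differential equations, and it shows that $v\in\mathcal H^j$ for all $j$.

Put $v_k=\partial_t^kv$ and

$$\mathcal E_k^2=\iint Q_0\tau^{-1}\big(|\partial_tv_k|^2+w|\partial_yv_k|^2\big)w^{n-1}.$$

The operator $\Lambda$ commutes with $\partial_t$. Hence

$$\partial_t^k\mathcal Nv=\mathcal Nv_k+k\big(K_t\,\partial_tv_k+w\Gamma_t\,\partial_yv_k\big)+\mathcal R_k,$$

where, by Lemma 3.1,

$$|\mathcal R_k|\le C_k\tau^{-1}\sum_{i=1}^k(1+|Y|_{i+s})\big(|\partial_tv_{k-i}|+w|\partial_yv_{k-i}|\big).$$

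Differentiate the projected equation $k$ times and test it with $-2Q_k\partial_tv_k$. The quadratic form which appears is the one in (3.7) plus $k$ times the one in (3.8). The term containing $\eta Q_k''$ is absorbed if $\eta\le\eta(k,\mu)$. We obtain

$$\mathcal E_k\le C_k\mathcal T_k+C_k\sum_{i=1}^k(1+|Y|_{i+s})\,\mathcal E_{k-i}.$$

By (3.10) and induction, $\mathcal E_k\le C_k\mathcal T_k$. The constants do not depend on $\eta$, $\mathcal V$ or $\mu$.

Let $\eta\to0$ and then let the degree tend to infinity. A weak limit $v$ satisfies the same bounds, and it solves $\mathcal Nv=F$ weakly against all polynomials in $y$. With $\tilde F=F-(\mathcal N-\Lambda)v$, this means

$$v_y=-w^{-n}\int_y^1w^{n-1}\tilde F\,dy. \tag{3.11}$$

The function $\tilde F$ involves only $F$, $v_t$, $v_{tt}$, $wv_y$ and $wv_{ty}$.

**Step 3. Pointwise estimates.** By evenness it suffices to consider $y\ge0$. We work on $t$-intervals of length one, where the weight $\tau^NZ^{-2}$ is comparable to a constant, and we omit this weight. Products with the coefficients are estimated by (3.10).

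Step 2 and Sobolev's inequality in $t$ bound $\partial_t^iv_t$ and $\partial_t^i\tilde F$ in $L^\infty_tL^2(w^{n-1}dy)$ by $C_i\mathcal T_{i+2}$. By (3.11) and the Cauchy–Schwarz inequality,

$$|\partial_t^iv_y|\le C_i\mathcal T_{i+2}\,w^{-n/2}.$$

Suppose that $|\partial_t^iv_y|\le C_i\mathcal T_{i+j}w^{-\varsigma}$ for all $i$, with some $j$ and some $0\le\varsigma\le n/2$. Put $\varsigma'=\max(\varsigma-\frac12,0)$. Integration in $y$ gives $|\partial_t^iv_t|\le C_i\mathcal T_{i+j+1}w^{-\varsigma'}$. Hence $|\partial_t^i\tilde F|\le C_i\mathcal T_{i+j+2}w^{-\varsigma'}$, and by (3.11) the same bound holds for $\partial_t^iv_y$. After finitely many steps, and after enlarging $s$, we have

$$|\partial_t^iv_t|+|\partial_t^iv_y|\le C_i\mathcal T_i .$$

Now put $y=\cos\vartheta$. For $|\vartheta|\le2\pi/3$, (3.11) reads

$$v_y=-\Big(\frac\vartheta{\sin\vartheta}\Big)^{2n}\int_0^1\varrho^{2n-1}\Big(\frac{\sin\varrho\vartheta}{\varrho\vartheta}\Big)^{2n-1}\tilde F(t,\cos\varrho\vartheta)\,d\varrho .$$

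So the map $\tilde F\mapsto v_y$ is bounded on $C^j_\vartheta$ for every $j$. In addition,

$$v_{\vartheta\vartheta}=\tilde F+(2n-1)\,y\,v_y,\qquad wv_y=-\sin\vartheta\,v_\vartheta .$$

We claim that $|\partial_t^i\partial_\vartheta^j(v_t,v_\vartheta)|\le C_{ij}\mathcal T_{i+j}$ for all $i,j$. The case $j=0$ was just proved. Assume the claim up to $j$. Then $\partial_t^i\tilde F$ is bounded in $C^j_\vartheta$ by $C\mathcal T_{i+j+1}$, and hence so is $\partial_t^iv_{\vartheta\vartheta}$. Since also $\partial_\vartheta v_t=\partial_tv_\vartheta$, the claim follows for $j+1$. Finally $v_y=-v_\vartheta/\sin\vartheta$, and a last enlargement of $s$ gives the lemma. $\square$

**Proposition 3.4.** *Assume (3.1). For every smooth $G$ there is a smooth $\dot X$ such that*

$$|\dot X|_k\le C_k\big([G]_{k+s}+|Y|_{k+s}[G]_s\big)\quad\text{for all }k,\qquad [\mathcal F'(X)\dot X-G]_0\le C[\mathcal F(X)]_s[G]_s .$$

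*Proof.* Take $v$ from Lemma 3.3. As $h_y(t,1)\le-c$, the equation $\mathcal F_2'(X)\dot X=G_2$ in (3.3) determines $\dot b$. Define $\dot q$ and $\dot f$ by (3.2). These formulas involve $v$ only through $Z^{-2}\nabla v$, so the first estimate follows. The remaining error is

$$Z^{-2}(\mathcal L-\mathcal L^\sharp)v+\frac{\dot b}b\,\partial_y(y\mathcal F_1),$$

and (3.4) gives the second estimate. $\square$

## 4. The nonlinear problem

### 4.1. Proof of Theorem 1.3

We fix $s\ge4$ as in Proposition 3.4 and put $\Psi(Y)=\mathcal F(X_{app}+Y)$. Recall that $\tau^2\le\mu^{-1}$ and $2N\ge N+2$. Hence, for $|Y|_s,|\dot X|_s\le\mu^{1/4}$,

$$[\Psi(Y)]_k\le C_k\mu^{-1}(1+|Y|_{k+s}),\qquad [\Psi(Y+\dot X)-\Psi(Y)-\Psi'(Y)\dot X]_0\le C|\dot X|_s^2. \tag{4.1}$$

Also $[\Psi'(Y)\dot X]_0\le C\mu^{-1}|\dot X|_s$ for every $\dot X$.

We define smoothing operators $\mathsf S_\theta$ as follows. Extend $\tau^NY$ to $t\in\mathbb R$, apply a smooth even Fourier cut-off at frequency $\theta$ in $t$ and $\vartheta$, restrict to $I$, and divide by $\tau^N$. These operators preserve parity and independence of $y$. For $\theta\ge1$ they satisfy

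$$|\mathsf S_\theta Y|_{k+j}\le C\theta^j|Y|_k,\qquad |(1-\mathsf S_\theta)Y|_k\le C\theta^{-j}|Y|_{k+j}.$$

**Step 1. The iteration.** Put $\theta_0=\mu^{-2/3}$, $\theta_{j+1}=\theta_j^{3/2}$ and $Y_0=0$. Let $\dot X_j$ be given by Proposition 3.4 with $Y=Y_j$ and $G=-\Psi(Y_j)$, and set

$$Y_{j+1}=Y_j+\mathsf S_{\theta_j}\dot X_j .$$

We prove by induction that

$$|Y_j|_{2s}\le\mu^{1/4},\qquad [\Psi(Y_j)]_0\le\theta_j^{-1}. \tag{4.2}$$

This holds for $j=0$, since $[\Psi(0)]_0\le C\mu^{3/4}$. Assume it up to $j$. By (4.1) and $\mu^{-1}\le\theta_i^{3/2}$, for $i\le j$ we have

$$|\dot X_i|_k\le C_k\theta_i^{3/2}(1+|Y_i|_{k+2s}).$$

Therefore, for $k\ge2s$,

$$1+|Y_{i+1}|_k\le C_k\theta_i^{2s+3/2}(1+|Y_i|_k).$$

We have $\prod_{i<j}\theta_i\le\theta_j^2$, and $(C_k)^j\le C_k'\theta_j$ with $C_k'$ independent of $j$ and $\mu$. So, for every $k$,

$$|Y_j|_k\le C_k\theta_j^{4s+4},\qquad [\Psi(Y_j)]_k+|\dot X_j|_k\le C_k\theta_j^{4s+6}.$$

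The exponents do not depend on $k$. Interpolating with (4.2) gives $[\Psi(Y_j)]_k\le C_k\theta_j^{-15/16}$ for every $k$. Proposition 3.4 then gives $|\dot X_j|_0\le C\theta_j^{-15/16}$, and a second interpolation gives

$$|\dot X_j|_k\le C_k\theta_j^{-7/8}\quad\text{for every }k .$$

The same bounds hold for all earlier indices. Hence $|Y_{j+1}|_k\le C_k\theta_0^{-7/8}=C_k\mu^{7/12}$, which proves the first half of (4.2).

For the second half, write

$$\Psi(Y_{j+1})=\big(\Psi(Y_j)+\Psi'(Y_j)\dot X_j\big)-\Psi'(Y_j)(1-\mathsf S_{\theta_j})\dot X_j+\text{(quadratic remainder)}.$$

By Proposition 3.4 and (4.1),

$$[\Psi(Y_{j+1})]_0\le C\big(\theta_j^{-15/8}+\theta_j^{3/2}\theta_j^{-3}\theta_j^{-7/8}+\theta_j^{-7/4}\big)\le\theta_{j+1}^{-1}$$

for small $\mu$. This completes the induction.

The sequence $Y_j$ converges in every norm to some $Y$. The triple $X=X_{app}+Y$ is smooth and solves $\mathcal F(X)=0$. By Lemma 2.2 and $|Y|_k\le C_k\mu^{7/12}$,

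$$\|\tau(X-X_0)\|_k\le C_k\mu^{1/2}\quad\text{for all }k. \tag{4.3}$$

**Step 2. The free boundary and the accretion rate.** By (2.2) and (4.3), $h-b_0^{-1/n}w$ is $O(\mu^{1/2}\tau^{-1})$ in $C^1$. It vanishes at $y=\pm1$, so

$$h=b_0^{-1/n}w\,\big(1+O(\mu^{1/2}\tau^{-1})\big).$$

This gives property 1 of Problem 1.2. The equation $\mathcal F_1=0$ gives (1.3). At $y=\pm1$ it reduces to $\beta h_y=0$, so $\beta=0$ and $u$ is tangent to the free boundary.

Since $A=O(\tau^{-2})$ and $\sigma=O(\mu\tau^2)$, we have

$$\Sigma\mathfrak h\,u^r=-U(1+\sigma A)=-U(1+O(\mu)).$$

A timelike vector with $u^r<0$ in the region $r_-<r<r_+$ is future directed. By continuity $u$ is future directed on all of $\Omega$. Together with (4.3), this proves (i).

The accretion rate is independent of $r$ and equals

$$2\pi\Big(\frac{\nu^2}{2(n+1)}\Big)^nJ\int_{-1}^1h^n\alpha\,dy .$$

At the entrance $\tau\asymp\mu^{-1/2}$, so $h^n\alpha=w^n(1+O(\mu))$. As $\nu^2=2r_0+O(\mu^2)$, (ii) follows.

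**Step 3. The sonic set.** For $r>r_+$, the definitions give

$$\mathcal M^{-2}=\frac{\sigma h}{2n\,\Xi},\qquad \Xi=(1-c_s^2)\,\frac{\mathfrak h+1}{2\mathfrak h}\,\big((1+\sigma A)^2+\sigma(1-z^2)B^2\big).$$

The functions $A$, $B^2$ and $h-w$ are $O(\tau^{-2})$ in $C^1$. Hence $\mathcal M^{-2}=\sigma w/(2n)+O(\mu)$ in $C^1(t,y)$.

Wherever $\mathcal M$ is close to $1$, we have $\sigma\ge n$ and $w\ge c$. There (1.9) gives

$$\partial_t\mathcal M^{-2}\le-c\mu^{1/2}+O(\mu)<0 .$$

At the entrance $\sigma>m>2n$. So the entrance is subsonic exactly on an interval $|y|<y_{en}$ with $0<y_{en}<1$. Each line $y=\text{const}$ with $|y|\le y_{en}$ meets the sonic set exactly once, transversally, and the other lines do not meet it. Finally, $\sigma(r_c)=m$ and $2n/m=2/(\gamma+1)$. This proves (iii) and the remaining part of property 3. $\square$

### 4.2. Proof of Theorem 1.4

Here $\mu$ is fixed and constants may depend on it. Represent the second solution by a triple $\tilde X$ with $\tilde f(t,0)=f(t,0)$. Then $\dot X=\tilde X-X$ has the form (3.2) for a smooth function $v$ which is even in $y$.

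Since $\mathcal F(X)=\mathcal F(\tilde X)=0$, the pair $G=\mathcal F'(X)\dot X$ satisfies

$$\|G\|_k\le C_k\|\dot X\|_4\|\dot X\|_{k+4}.$$

By (3.3) and (3.4), $\mathcal L=\mathcal L^\sharp$ and $\mathcal Nv=Z^2G_1/\mathfrak a$.

At $t=t_{en}$ we have $\dot b=0$ and $\dot f_y=0$. Hence $v_y=0$ and $Z^{-2}v_t=\tilde A-A$ there. The coefficient $K$ has the sign of $\Delta-(c_s^{-2}-1)\Sigma(u^r)^2$. So the assumption on $\tilde\psi_r$ says that $v_t=0$ on the part of the entrance where $K\le0$. At $t=t_{ex}$ we have $K<0$ by Lemma 3.1.

Both boundary contributions in (3.6) are therefore nonnegative. With $Q=Q_0$, (3.7) yields

$$\mathcal E:=\Big(\iint_{I\times[-1,1]}(v_t^2+wv_y^2)\,w^{n-1}\Big)^{1/2}\le C\|G\|_0\le C\|\dot X\|_4^2 .$$

For $k$ large, depending only on $n$, interpolation between this weighted $L^2$ norm and $C^k$ gives

$$\|\nabla v\|_4\le C\,\mathcal E^{3/4}\|\nabla v\|_k^{1/4}.$$

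By (3.2) and the second identity in (3.3), $\|\dot X\|_4\le C(\|\nabla v\|_4+\|G\|_4)$. Combining these estimates,

$$\|\dot X\|_4\le C\|\dot X\|_4\Big(\|\dot X\|_4^{1/2}\|\dot X\|_{k+2}^{1/4}+\|\dot X\|_8\Big).$$

If $k_0\ge\max(k+3,9)$ and the two solutions are close enough in $C^{k_0}$, this forces $\dot X=0$. $\square$
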